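\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf\boldmath #1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tZ}{\tilde{\mathbb{Z}}}
\newcommand{\tC}{\tilde{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\gl}{\mathfrak{g}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Barr}{Bar}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\coker}{coker}

\title{Computing homotopy groups in singly exponential time\\ with an optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

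\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that computes the homotopy group $\pi_k(Y)$ of a $1$-connected simplicial complex $Y$ with $n$ simplices in time $2^{k^{O(1)}}n^{O(k)}$, with absolute implied constants. \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'{\i}nek, and Wagner obtained polynomial time for each fixed $k$, with no bound on the degree of the polynomial. Under the Exponential Time Hypothesis, our exponent $O(k)$ cannot be replaced by $o(k)$. The theorem also shows that the homotopy groups of spheres are computable in time $2^{k^{O(1)}}$.

The algorithm works with a model of the Bousfield--Kan tower in which each coordinate of each twisting function depends only on a part of $Y$ whose size is bounded in terms of~$k$.
\end{abstract}

\section{Introduction}

The homotopy groups of a $1$-connected finite simplicial complex $Y$ are finitely generated Abelian groups, and they are notoriously hard to determine. We study how many steps are needed to compute $\pi_k(Y)$, as a function of both $k$ and the number $n$ of simplices of~$Y$.

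\heading{Earlier algorithms. }
Brown \cite{Brown} proved that $\pi_k(Y)$ is computable. Further algorithms came from the theory of effective homology \cite{RS}. One of them, due to Romero and Sergeraert \cite{RoS}, uses the Bousfield--Kan spectral sequence.

The strongest general bound on the running time is due to \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'{\i}nek, and Wagner \cite[Theorem~1.1]{CKMVW}: for each fixed $k$, polynomial time suffices. Their algorithm composes polynomial-time procedures along a Postnikov system. They bound neither the degree nor the coefficients of the resulting polynomial in terms of $k$, and they suggest a finer analysis as a question.

For variable $k$, Allen \cite{Allen} analyzed Brown's algorithm for odd spheres and for spaces with finite homotopy groups. Cranford and Rowley \cite{CR} obtained doubly exponential bounds on the size of Postnikov stages of spaces with finite homology. We know of no earlier singly exponential algorithm, even for $Y=S^2$.

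\begin{theorem}\label{t:main}
There are an absolute constant $C$ and a deterministic algorithm that, given $k\ge2$ and a $1$-connected simplicial complex $Y$ with $n$ simplices, computes the isomorphism type of $\pi_k(Y)$ in time at most
\[
2^{k^C}\,n^{Ck}.
\]
\end{theorem}

In particular, the problem is solvable in exponential time when $k$ is a part of the input, written in unary. For $d\le k$, the sphere $S^d$ has a triangulation with fewer than $2^{k+2}$ simplices, and the $k$th stable stem is $\pi_{2k+2}(S^{k+2})$. This gives the following.

\begin{corol}
The groups $\pi_k(S^d)$, $2\le d\le k$, and the $k$th stable homotopy group of spheres are computable in time $2^{k^{O(1)}}$.
\end{corol}

\heading{Hardness results. }
Computing $\pi_k(Y)$ is \#P-hard by Anick \cite{An89}. With parameter $k$, it is W[1]-hard by Matou\v{s}ek \cite{Mat} and W[2]-hard by Skotnica \cite{Sko}. The next statement shows that the exponent of $n$ in Theorem~\ref{t:main} is optimal up to a constant factor.

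\begin{prop}\label{p:lower}
Assume the Exponential Time Hypothesis. Then there is no computable function $F$ such that the rank of $\pi_k(Y)$ can be found in time $F(k)n^{o(k)}$, even for $4$-dimensional $1$-connected~$Y$.
\end{prop}

This is implicit in the reductions of \cite{An89,Sko}, and we do not claim it as new. Section~\ref{s:lower} contains a short direct proof.

\heading{What is not proved. }
Theorem~\ref{t:main} concerns finite complexes. The paper \cite{CKMVW} also treats simple spaces and infinite simplicial sets with polynomial-time homology, and it constructs Postnikov systems. We do not improve those results.

Our bound has the form $n^{O(k)}$ only when $\log n\ge k^{C-1}$. We do not know whether the factor $2^{k^C}$ can be reduced to $2^{O(k)}$, even for spheres.

\heading{Methods. }
As in \cite{RoS}, we approximate $Y$ using iterated free Abelian groups \cite{BK}. We replace these groups by chain complexes of finite type with the perturbation techniques of effective homology \cite{RS}. Three further ingredients control the running time.

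First, the chain homotopies involved contain sums whose length is the absolute value of a large integer. We keep these sums in symbolic form and evaluate them by interpolation at the very end (Section~\ref{s:prelim}). The use of polynomial functions on Eilenberg--MacLane spaces was suggested by Ekedahl's work \cite{Ek}.

Second, we pass to a model of $Y$ of bounded degree, and we make all constructions natural with respect to collapsing subcomplexes. Every coordinate can then be computed in a quotient whose size does not depend on $n$ (Sections~\ref{s:tools} and~\ref{s:tower}). This idea was inspired by Weiss's manifold calculus \cite{We}.

Third, computing kernels over $\Z$ in $k$ consecutive stages could produce integers with $n^{\Theta(k^2)}$ digits. We therefore use the tower only with finite coefficients, handling its exact sequences by polycyclic sequences in the spirit of \cite{FV}. The rank, the torsion at large primes, and a bound on the remaining torsion all come from one linear computation based on a theorem of Curtis \cite{Cu} (Section~\ref{s:alg}).

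\section{Preliminaries and a calculus of terms}\label{s:prelim}

\subsection{Conventions}

Since $\pi_2(Y)=H_2(Y)$, we assume $k\ge3$, and we put $K:=5k$. A quantity is \emph{small} if it is at most $2^{k^{O(1)}}$, and \emph{moderate} if it is at most $2^{k^{O(1)}}n^{O(k)}$. All implied constants are absolute. A small number raised to the power $k^{O(1)}$ remains small, while a moderate number may only be raised to a constant power.

Smith and Hermite normal forms of integer matrices, together with the transformation matrices, are computable in polynomial time \cite{KB}. The same is therefore true of kernels, homology groups, and solutions of linear systems.

\heading{Simplicial notions. }
We refer to \cite{May,GJ} for background. For a pointed set or simplicial set $S$, let $\tZ S\subset\Z[S]$ be the kernel of the augmentation. Let $\eta\colon S\to\tZ S$ be the map $x\mapsto\langle x\rangle:=[x]-[*]$. The normalized chain complex of a simplicial Abelian group $A$ is denoted by $NA$ and regarded as a direct summand of $A$. We put $\tC(S):=N\tZ S$.

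By the Dold--Kan correspondence, chain maps $NA\to NA'$ correspond to homomorphisms $A\to A'$, and chain homotopies yield simplicial homotopies. Pointed maps $S\to A$ correspond to chain maps $\tC(S)\to NA$. By the Eilenberg--Zilber theorem \cite{EM,DP}, the diagonal and the total complex of a bisimplicial Abelian group are naturally chain homotopy equivalent.

In degrees at most $K$, the formulas behind these statements are integer combinations of simplicial operators, or of pairs of them. There are only $2^{O(K)}$ such operators, and the classical formulas can be written down in small time.

\heading{Equivalences and reductions. }
An \emph{equivalence} $(f,g,h)$ from a chain complex $M$ to $M'$ consists of a quasi-isomorphism $f\colon M\to M'$, a chain map $g\colon M'\to M$, and a homotopy $h$ with $\id-gf=\partial h+h\partial$. Equivalences compose by the rule $(f'f,\ gg',\ h+gh'f)$.

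An equivalence is a \emph{reduction} if $fg=\id$ and $fh$, $hg$, $hh$ all vanish. If $fg=\id$, one obtains a reduction by replacing $h$ with $h'\partial h'$, where $h'=(\id-gf)h(\id-gf)$.

\begin{lemma}[Basic perturbation lemma; see {\cite[Theorem~50]{RS}}]\label{l:bpl}
Let $(f,g,h)$ be a reduction from $(M,\partial)$ to $(M',\partial')$. Let $\partial+\delta$ be another differential on $M$ such that every element is killed by some power of $h\delta$. Put $\varphi=\sum_{i\ge0}(-h\delta)^i$ and $\psi=\sum_{i\ge0}(-\delta h)^i$. Then $(f\psi,\varphi g,\varphi h)$ is a reduction from $(M,\partial+\delta)$ to $(M',\partial'+f\psi\delta g)$.
\end{lemma}

\subsection{Terms}

\begin{defn}
An \emph{integer term} is built from integer constants and variables by products of two terms, finite sums, and \emph{long sums}
\[
\sum_{i=0}^{u-1}F .
\]
Here $u$ and $F$ are terms, and $i$ is a new variable that may occur in $F$. For $u<0$, the long sum means $-\sum_{i=u}^{-1}F$.

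An element of $\Z^r$, or of any finite direct sum, is described by a tuple of terms. An element of a finite set is described by its name. A term for an element of $\Z[S]$ or $\tZ S$ is built from \emph{symbols} $[E]$ or $\langle E\rangle$, respectively, where $E$ is a term for an element of $S$. The allowed operations are finite sums, long sums, and multiplication by integer terms.

Constants, names, and free variables have \emph{depth} $0$. The depth of a compound term is one more than the largest depth of its immediate constituents. \emph{An occurrence of the variable $i$ bound by $\sum_{i=0}^{u-1}$ has the depth of $u$.} The \emph{width} of a term is the largest number of entries in one of its finite sums or tuples, and is taken to be at least~$2$.
\end{defn}

Substituting terms of depth at most $t$ for the free variables raises the depth by at most $t$. A term of depth $t$ and width $w$ has at most $w^{t+1}$ nodes.

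\begin{lemma}[Evaluation]\label{l:eval}
Consider an integer term of depth $t\ge1$ and width $w$. Suppose that its constants and the values of its free variables have at most $b$ bits. Then the term can be evaluated in time $(w2^t)^{O(t)}b^{O(1)}$, and its absolute value is at most $(2^{b+t}w)^{2^t}$.
\end{lemma}

\begin{proof}
Give each variable of depth $\tau$ the weight $2^\tau$. We claim that a subterm of depth $\tau$ is a rational polynomial of weighted degree at most $2^\tau$. This is clear for sums and products. For a long sum, $\sum_{i=0}^{u-1}i^a$ is a polynomial of degree $a+1$ in $u$, and the weighted degree of $u$ is at most the weight of $i$. So summation raises the weighted degree by at most the weight of $i$, which is at most $2^{\tau-1}$. The claim follows by induction.

In particular, each summand $F$ has degree at most $2^t$ in $i$. Newton's formula gives
\[
\sum_{i=0}^{u-1}F(i)=\sum_{a=0}^{2^t}\binom{u}{a+1}(\Delta^aF)(0),
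\]
where $\Delta$ is the forward difference. The right-hand side needs only $u$ and $F(0),\dots,F(2^t)$. Thus a recursive evaluation makes $(w2^t)^{O(t)}$ calls.

Put $q=2^{b+t}w$, and suppose that each variable of depth $\tau$ has absolute value at most $q^{2^\tau}$. By induction, the same holds for each subterm of depth $\tau$; for a long sum, use the bound $|u|\max_{|i|\le|u|}|F(i)|$. The values $0,\dots,2^t$ substituted during the evaluation are at most $q$. Hence all numbers that occur have $2^{O(t)}\log q$ bits.
\end{proof}

\heading{The cost of a map. }
A map $\varphi$ has \emph{cost} at most $c$ if it comes with an explicit rule that turns each term $E$ into a term for $\varphi(E)$ and raises the depth by at most $c$. This must hold whatever depths are assigned to the free variables of $E$. The \emph{width} and the \emph{constants} of $\varphi$ are those that the rule introduces. All our rules are assembled as follows.

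\begin{enumerate}
\item[(C1)] Costs add up under composition. A sum of maps of cost at most $c$ has cost at most $c+O(1)$.
\item[(C2)] A map on $\Z^r$ given by a term of depth $c$ in $r$ variables has cost at most $c$, by substitution. In particular, a linear map given by a matrix has cost $O(1)$.
\item[(C3)] Let $\varphi$ be a homomorphism defined on $\Z[S]$, and let $x\mapsto\varphi([x])$ have cost $c$. Then $\varphi$ has cost at most $c+O(1)$. Indeed, we keep the outer finite sums, long sums, and scalar factors of a term, and we replace each of its outermost symbols. If the values of $\varphi$ are tuples, we do this for each component. The same applies to $\tZ S$. In particular, $\cost(\tZ\psi)\le\cost(\psi)+O(1)$ for every pointed map $\psi$.
\end{enumerate}

Long sums are never expanded in this process. Thus, as long as the depths are $k^{O(1)}$ and the widths and the bit lengths of constants are small, the resulting terms can be written down in small time.

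\section{A toolbox of natural constructions}\label{s:tools}

\subsection{A model of bounded degree}

By a \emph{cell} of a simplicial set with a single vertex we mean a nondegenerate simplex of positive dimension. Faces are understood to be iterated, and each cell is a face of itself.

\begin{lemma}\label{l:model}
In moderate time one can construct a simplicial set $X$ with a single vertex that is homotopy equivalent to the $(k+1)$-skeleton of $Y$. It has at most $2^{O(k^2)}n^2$ cells, and each cell is a face of at most $2^{O(k^2)}$ cells.
\end{lemma}

\begin{proof}
Let $Y'$ be the barycentric subdivision of the $(k+1)$-skeleton. It has at most $2^{O(k\log k)}n$ simplices. Its vertices fall into classes $0,\dots,k+1$ according to dimension, and each simplex has at most one vertex in each class. Let $R_i$ be a rooted binary tree of height $O(\log 2n)$ whose leaves are the vertices of class $i$. The root is not counted as a leaf.

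To a simplex $\psi$ of $Y'$ assign a box in $\prod_iR_i$. Its $i$th factor is the path from the root to the vertex of $\psi$ in class $i$, or the root alone if there is no such vertex. Let $Z$ consist of the points of these boxes in which at least one coordinate is a leaf. This is a cubical complex with at most $2^{O(k\log k)}n\cdot O(\log 2n)^{k+2}\le2^{O(k\log k)}n^2$ cubes.

For a vertex $v$ of class $i$, let $Z_v=\{z\in Z:z_i=v\}$. These subcomplexes cover $Z$. An intersection $\bigcap_{v\in\phi}Z_v$ is nonempty exactly when $\phi$ is a simplex of $Y'$. In that case it is contractible, since we can move the remaining coordinates to the roots. By the nerve theorem, $Z\simeq Y'$.

Each cube of $Z$ is incident with $2^{O(k)}$ others. So each vertex of the barycentric subdivision of $Z$ lies in $2^{O(k^2)}$ simplices. We regard this subdivision as a simplicial set and obtain $X$ by collapsing a spanning tree.
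\end{proof}

Then $X$ is $1$-connected, and $\pi_i(X)\cong\pi_i(Y)$ for $i\le k$. For a set $S$ of cells, let $X_S$ be obtained from $X$ by collapsing to the vertex all cells that have no face in $S$. These cells span a simplicial subset, so there is a quotient map $X\to X_S$. \emph{If $|S|\le K$, then $X_S$ has a small number of cells.} We do not need $X_S$ to be $1$-connected.

\subsection{The bar complex of a lattice}

For $A=\Z^r$, let $\Barr(A)$ be the unnormalized bar complex, with $\Barr_q(A)=\Z[A^q]$. Its homology is naturally the exterior algebra $\Lambda^*A$.

\begin{lemma}\label{l:torus}
There is a reduction from $\Barr(A)$ to $\Lambda^*A$, the latter with zero differential, that induces the natural isomorphism in homology. It commutes with the maps $\Z^r\to\Z^{r'}$ that delete coordinates. In degrees at most $K$, its maps have cost $O(K)$, width $(r+2)^{O(K)}$, and constants $0,\pm1$.
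\end{lemma}

\begin{proof}
We compare two free resolutions of $\Z$ over the group ring $\Z[A]$. The bar resolution has the contraction $s(a_0[a_1|\cdots|a_q])=[a_0|a_1|\cdots|a_q]$. The Koszul resolution is $\Z[A]\otimes\Lambda^*A$, where the boundary of the $l$th basis vector $e_l\in\Lambda^1A$ is $[e_l]-[0]$. It is a tensor product of $r$ resolutions for the group $\Z$, and so it has the contraction
\[
s'([a]\,e_I)=\sum_{l<\min I}\ \sum_{i=0}^{a_l-1}\,[(0,\dots,0,i,a_{l+1},\dots,a_r)]\ e_l\wedge e_I ,
\]
where $\min\emptyset=r+1$.

In degree $0$, let $f$ and $g$ be the identity of $\Z[A]$, and let $h=0$. In higher degrees, define $\Z[A]$-linear maps by prescribing them on the standard basis elements:
\[
f=s'f\partial,\qquad g=sg\partial,\qquad h=s(\id-gf-h\partial).
\]
The usual induction shows that $f,g$ are chain maps and that $\id-gf=\partial h+h\partial$. The maps $\partial$, $s$, $s'$ have cost $O(1)$, and so has translation by a tuple of variables. Hence, on a basis element of degree $q$ with variable entries, $f,g,h$ are given by terms of depth $O(q)$. Now (C2) and (C3) apply.

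Deleting coordinates commutes with $\partial$, $s$, $s'$, and it sends basis elements to basis elements or to $0$. By induction, it commutes with $f,g,h$.

Finally, tensor with $\Z$ over $\Z[A]$. The map $fg$ is homotopic to the identity of a complex with zero differential, so $fg=\id$. Modifying $h$ as in Section~\ref{s:prelim} gives a reduction.
\end{proof}

\subsection{Chains on a simplicial Abelian group}

A \emph{based complex} is a chain complex $V$ of free Abelian groups that vanishes in degrees $\le0$, with a finite basis in each degree and a linear order on all the basis elements. We write $|e|$ for the degree of $e$. A \emph{projection} $V\to V'$ is a chain map that sends some basis elements, the \emph{kept} ones, bijectively and monotonically onto the basis of $V'$, and sends the others to~$0$.

Let $P=P(V)$ be the simplicial Abelian group with $(NP)_d=V_{d+1}$. The group $P_d$ has a basis consisting of the pairs $(e,\sigma)$, where $\sigma\colon[d]\to[|e|-1]$ is a monotone surjection. We order this basis lexicographically. Let $BP:=P\otimes\tZ S^1$. This is the diagonal of the degreewise nerve of $P$, so $(BP)_d=(P_d)^d$.

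\begin{prop}\label{p:psi}
For each based complex $V$ there are a based complex $\Psi V$ and an equivalence from $\tC(BP(V))$ to $\Psi V$, natural with respect to projections, with the following properties.
\begin{enumerate}
\item[\rm(a)] Each basis element of $\Psi V$ of degree $d$ has a set of \emph{parents}. These are basis elements of $V$ whose degrees add up to at most $d$. A projection $V\to V'$ induces the projection $\Psi V\to\Psi V'$ that keeps an element exactly when all its parents are kept.
\item[\rm(b)] Suppose that $V$ has at most $a^d$ basis elements in each degree $d\le K$, where $a\ge1$. Then $\Psi V$ has at most $(2^{K+2}a)^d$. They can be listed, with their parents, in time $2^{k^{O(1)}}a^{O(K)}$ from the basis of $V$ alone.
\item[\rm(c)] Suppose that $a$ is small. Let $d\le K-2$, and let the entries of the differential of $V$ in degrees $\le d+2$ have at most $b$ bits. Then in degrees $\le d$ the maps of the equivalence have cost $k^{O(1)}$ and small width. Their constants and the entries of the differential of $\Psi V$ have at most $\beta_0b$ bits, with $\beta_0$ small, and they are computable in time polynomial in $\beta_0b$. The bounds on the cost, the width, and $\beta_0$ depend only on $k$ and~$a$.
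\end{enumerate}
\end{prop}

\begin{proof}
We compose three equivalences.

\heading{Step 1: the double complex. }
The Eilenberg--Zilber theorem gives a natural equivalence from $N\Z[BP]$ to the total complex of the unnormalized double complex $\Barr_q(P_d)$. Its maps are combinations of linear substitutions in the symbols, so they have cost $O(1)$.

\heading{Step 2: the bar direction. }
The total complex is a perturbation of $\bigoplus_d\Barr(P_d)$ by $\delta=(-1)^q\sum_i(-1)^i\partial_i$, where the $\partial_i$ are the face operators of $P$. Apply Lemma~\ref{l:torus} to each $P_d$. The map $h\delta$ lowers $d$, so Lemma~\ref{l:bpl} applies. In degrees at most $K$, its series have at most $K+2$ nonzero terms. Thus the perturbed maps have cost $k^{O(1)}$.

A projection $V\to V'$ deletes coordinates in each $P_d$, so everything so far is natural. We pass to the kernels of the surjections induced by $V\to0$. This gives an equivalence from $\tC(BP)$ to a complex
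\[
M=\bigoplus_{q\ge1,\ d\ge0}\Lambda^qP_d ,\qquad\text{with $\Lambda^qP_d$ in degree $q+d$.}
\]
The differential of $M$ is the sum of $f\delta g=(-1)^q\sum_i(-1)^i\Lambda^q(\partial_i)$ and of maps that increase~$q$.

\heading{Step 3: blocks. }
Each monomial $(e_1,\sigma_1)\wedge\dots\wedge(e_q,\sigma_q)$ determines a multiset $\mu=\{e_1,\dots,e_q\}$. Let the \emph{block} $M_\mu$ be the span of the monomials with multiset $\mu$. Let $\partial^0$ be the map $f\delta g$ that we would obtain if $V$ had zero differential. It preserves blocks.

Write $\mu(e)$ for the multiplicity of $e$, and let $P^e$ be the simplicial Abelian group whose normalized complex is $\Z$ in degree $|e|-1$. Up to sign and a shift by $q$, the complex $(M_\mu,\partial^0)$ is the chain complex of the degreewise tensor product
\[
\bigotimes_{e:\,\mu(e)>0}\Lambda^{\mu(e)}P^e .
\]
The factor indexed by $e$ vanishes in simplicial degrees below $|e|-1$, and $q$ is at least the number of factors. By the Eilenberg--Zilber theorem, $(M_\mu,\partial^0)$ is exact in degrees below
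\[
\|\mu\|:=\sum_{e:\,\mu(e)>0}|e| .
\]
Since it consists of finitely generated free groups, it has a reduction to the subcomplex formed by the cycles in degree $\|\mu\|$ and by everything in higher degrees.

We choose this reduction, and a basis of the subcomplex, degree by degree with a deterministic Smith normal form algorithm. The choice then depends only on the sequence of pairs $(|e|,\mu(e))$, listed in the order of the basis of~$V$.

The rest of the differential of $M$ is a perturbation of $\partial^0$. Each of its components either increases $q$, or preserves $q$ and decreases $\sum_e\mu(e)|e|$. The homotopy just chosen preserves blocks, and in a given degree only finitely many blocks are nonzero. So Lemma~\ref{l:bpl} applies again. Let $\Psi V$ be the resulting complex, with its basis ordered lexicographically by $\mu$ and then within each block.

\heading{Proof of (a). }
The parents of a basis element coming from $M_\mu$ are the distinct members of $\mu$. Its degree is at least $\|\mu\|$. A projection kills the blocks containing an element that is not kept. It maps each other block identically to a block with the same sequence of pairs. So it commutes with the block reductions, and hence with the formulas of Lemma~\ref{l:bpl}.

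\heading{Proof of (b). }
A block contributes to degree $d$ only if $\|\mu\|\le d$ and $q\le d$. There are at most $2^d$ choices for the sequence of degrees of the distinct members of $\mu$. There are then at most $a^d$ choices for the members and $2^d$ choices for the multiplicities. The block has rank at most $(2^d)^q\le2^{Kd}$ in degree $d$. This proves the bound. The listing is a direct enumeration, with a linear computation of small size for each block.

\heading{Proof of (c). }
The maps in degrees $\le d$ involve only $P_0,\dots,P_{d+1}$, and thus only $V$ in degrees $\le d+2$. If $a$ is small, then these groups and the relevant part of $M$ have small rank. We find the matrix of the differential of $M$ by applying Lemma~\ref{l:eval} to the terms from Step~2. Its entries have at most a small multiple of $b$ bits.

In Step 3 we do not expand the perturbation series as terms. Their sums are $(\id+h\delta)^{-1}$ and $(\id+\delta h)^{-1}$, which are inverses of unipotent integer matrices of small size. We compute these inverses. By Hadamard's inequality, the bit length is again multiplied by a small factor. The maps of Step~3 are then given by matrices, and so they have cost $O(1)$.
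\end{proof}

\subsection{Iterated free Abelian groups}

Fix a linear order on the cells of $X$. For $1\le j\le k$ put
\[
A_j=A_j(X):=\tZ^jX,\qquad V_j=V_j(X):=\Psi^{j-1}\tC(X).
\]
We use the same notation for the quotients $X_S$. A simplex of $A_j$ is described by a term with $j$ levels of symbols. Simplicial operators just rename the innermost simplices, and so they have cost~$0$.

The \emph{support} of a basis element of $V_1$ is the corresponding cell. The support of a basis element of $V_{j+1}$ is the union of the supports of its parents. By Proposition~\ref{p:psi}(a), the support of $e$ has at most $|e|$ cells. Moreover, $V_j(X)\to V_j(X_S)$ is a projection, and it keeps $e$ whenever $S$ contains the support of~$e$.

By Proposition~\ref{p:psi}(b), the number of basis elements of $V_j(X)$ in each degree $d\le K$ is at most $(2^{O(k^2)}n^2)^d$. This is moderate, and the elements can be listed with their supports in moderate time.

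\begin{prop}\label{p:iter}
There are equivalences $(f_j,g_j,h_j)$ from $NA_j$ to $V_j$ that are natural with respect to the maps $X\to X_S$. For $X_S$ with $|S|\le K$, and in degrees at most $K-2j$, they have cost $k^{O(1)}$, small width, and constants of small bit length. Their rules and the differential of $V_j(X_S)$ are computable in small time.
\end{prop}

\begin{proof}
For $j=1$ we take the identity. Suppose that $(f_j,g_j,h_j)$ is given, and let $P=P(V_j)$. Since $V_j\cong NP\otimes\tC(S^1)$, the shuffle and Alexander--Whitney maps are natural quasi-isomorphisms $u\colon V_j\to NBP$ and $v\colon NBP\to V_j$ with $vu=\id$.

Let $F\colon A_j\to BP$ and $G\colon BP\to A_j$ be the homomorphisms corresponding to $uf_j$ and $g_jv$. Then $F$ is a weak equivalence, and $GF$ corresponds to $g_jf_j$. So $h_j$ yields a pointed simplicial homotopy $H$ between $GF$ and the identity. The maps $\tZ F$, $\tZ G$ and the prism operator of $H$ form an equivalence from $NA_{j+1}=\tC(A_j)$ to $\tC(BP)$. We compose it with the equivalence of Proposition~\ref{p:psi}. All of this is natural.

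Now consider $X_S$ with $|S|\le K$. By Proposition~\ref{p:psi}(b), one small value of $a$ works for all $j\le k$. The maps $F$, $G$, $H$ are sums of $2^{O(K)}$ composites of simplicial operators with $uf_j$, with $g_jv$, and with one of $\id$, $g_jf_j$, $h_j$, respectively. By (C1)--(C3), there is $c_0=k^{O(1)}$, independent of $j$, such that
\begin{gather*}
\cost(f_{j+1})\le\cost(f_j)+c_0,\qquad \cost(g_{j+1})\le\cost(g_j)+c_0,\\
\cost(h_{j+1})\le\max\{\cost(h_j),\ \cost(f_j)+\cost(g_j)\}+c_0 .
\end{gather*}
Hence all costs are $O(kc_0)$. The widths introduced at each level have a small bound independent of $j$. At each level, the bit length of the constants is multiplied by at most a fixed small factor, so it remains small. Finally, level $j+1$ in degree $d$ refers to level $j$ only in degrees at most $d+2$.
\end{proof}

\section{A tower with locally computable twisting}\label{s:tower}

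\heading{The Bousfield--Kan cube. }
For $U\subseteq\{1,\dots,k\}$ let $A_U:=\Phi_1\cdots\Phi_kX$, where $\Phi_i=\tZ$ for $i\in U$ and $\Phi_i=\id$ otherwise. Thus $A_\emptyset=X$, and $A_U=A_{|U|}$ for $U\neq\emptyset$. Inserting $\eta$ gives maps $A_{U'}\to A_U$ for $U'\subseteq U$, and they form a commutative cube. These maps are not homomorphisms in general, but by (C3) they have cost $k^{O(1)}$. We use the following consequence of Dundas's higher Hurewicz theorem.

\begin{theorem}[{\cite[2.6]{Du}; see also \cite[Sections 2 and 3]{BH}}]\label{t:dundas}
If $X$ is $1$-connected, then the map from $X$ to the homotopy limit of the $A_U$, $U\ne\emptyset$, is $(k+2)$-connected.
\end{theorem}

Let $\Delta^U$ be the simplex with vertex set $U$. Let $Q_j$ be the pointed simplicial set such that a pointed map $L\to Q_j$ is a family of pointed maps
\[
x_U\colon L\wedge\Delta^U_+\to A_U,\qquad 1\le|U|\le j,
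\]
compatible with the maps of the cube. The simplices $\Delta^U$ form a cofibrant diagram of contractible spaces, and the $A_U$ are Kan complexes. So $Q_k$ is a model of the homotopy limit in Theorem~\ref{t:dundas}.

\heading{Twisted towers. }
Put $\Sigma_j:=\bigvee_{|U|=j}\Delta^U/\partial\Delta^U$, where $\Delta^0/\emptyset=S^0$. For a pointed simplicial set $L$, let
\[
\CC_j(L):=\Hom\bigl(\tC(L\wedge\Sigma_j),V_j\bigr).
\]
This is a chain complex with differential $Dc=\partial c-(-1)^{\deg c}c\partial$.

We consider towers $T_k\to\dots\to T_0=*$ of the following form. A pointed map $L\to T_j$ is a tuple $(c_1,\dots,c_j)$ of elements $c_l\in\CC_l(L)_0$ satisfying
\begin{equation}\label{e:tw}
Dc_l=\kappa_l(c_1,\dots,c_{l-1}),\qquad l=1,\dots,j.
\end{equation}
Here the \emph{twisting function} $\kappa_l$ assigns to each pointed map $L\to T_{l-1}$ a cycle in $\CC_l(L)_{-1}$, naturally in $L$. The case $L=\Delta^i_+$ describes the $i$-simplices of~$T_j$.

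The map $T_j\to T_{j-1}$ is a Kan fibration, for the following reason. Let $L'\subseteq L$ be a weak equivalence. Suppose that we are given $(c_1,\dots,c_{j-1})$ on $L$ and $c_j$ on $L'$. Extend $c_j$ by zero to $\bar c_j$. Then $\kappa_j(c_1,\dots,c_{j-1})-D\bar c_j$ is a cycle in the acyclic complex $\CC_j(L/L')$. If $Dc'$ equals this cycle, then $\bar c_j+c'$ is the required extension. We call this procedure \emph{filling}.

Let $\mathcal E_j$, $\mathcal F_j$, $\mathcal B_j$ be the simplicial Abelian groups that represent the $0$-chains, the $0$-cycles, and the $(-1)$-cycles of $\CC_j(-)$. Then $\mathcal E_j$ is contractible, by extension by zero. The map $D\colon\mathcal E_j\to\mathcal B_j$ is a fibration with fiber $\mathcal F_j$, and $T_j$ is its pullback along $\kappa_j$. Thus
\begin{equation}\label{e:fib}
T_j\longrightarrow T_{j-1}\xrightarrow{\ \kappa_j\ }\mathcal B_j
\end{equation}
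is a homotopy fiber sequence. By the Dold--Kan correspondence, $[L,\mathcal F_j]=H_0\CC_j(L)$ and $[L,\mathcal B_j]=H_{-1}\CC_j(L)$ for pointed homotopy classes.

\begin{prop}\label{p:tower}
There is a tower of the form \eqref{e:tw}, with $T_k$ weakly equivalent to $Q_k$, and there is a small number $\beta\ge1$ such that the following holds. Let $L$ have dimension at most $k+2$ and $\lambda$ nondegenerate simplices.
\begin{enumerate}
\item[\rm(a)] The groups $\CC_j(L)_i$ for $i=0,-1,-2$, and the matrices of $D$ between them, can be computed in time $\lambda^{O(1)}$ times a moderate factor.
\item[\rm(b)] Suppose that the coordinates of a map $L\to T_{j-1}$ have at most $b\ge1$ bits. Then $\kappa_j$ can be evaluated on it in time $(\lambda b)^{O(1)}$ times a moderate factor. The coordinates of the result have at most $\beta b$ bits.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.}
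Let $x=(x_U)_{|U|<j}$ be a pointed map $L\to Q_{j-1}$. For $|U|=j$, the maps $x_{U'}$ with $U'\subsetneq U$, followed by the maps of the cube, glue to a map $L\wedge\partial\Delta^U_+\to A_j$. Regard it as a chain map into $NA_j$. Extend it by zero on the other nondegenerate simplices of $L\wedge\Delta^U_+$, and call the result $y_U$.

The maps $-Dy_U$ vanish on $L\wedge\partial\Delta^U_+$. Together they form a $(-1)$-cycle
\[
z(x)\in\Hom\bigl(\tC(L\wedge\Sigma_j),NA_j\bigr),
\]
which is natural in $L$. The lifts of $x$ to $Q_j$ are the families $y_U+\hat c$ with $D\hat c=z(x)$. We write them as $(x,\hat c)$. In particular, $Q_j\to Q_{j-1}$ is a Kan fibration, by filling.

We define $\kappa_j$ together with maps $\theta_j\colon T_j\to Q_j$, starting from $T_0=Q_0=*$. For $t\colon L\to T_{j-1}$ put
\begin{equation}\label{e:kappa}
\kappa_j(t):=f_j\,z(\theta_{j-1}t),\qquad
\theta_j(t,c):=\bigl(\theta_{j-1}t,\ g_jc+h_j\,z(\theta_{j-1}t)\bigr).
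\end{equation}
Write $z=z(\theta_{j-1}t)$. If $Dc=f_jz$, then
\[
D(g_jc+h_jz)=g_jf_jz+(\partial h_j+h_j\partial)z=z .
\]
So $\theta_j$ is well defined.

Suppose that $\theta_{j-1}$ is a weak equivalence. Then the pullback of $Q_j$ along $\theta_{j-1}$ is weakly equivalent to $Q_j$, and $T_j$ maps to this pullback over $T_{j-1}$. Consider the two fibers over a vertex $t$. They are nonempty exactly when $f_jz$, respectively $z$, is a boundary. These conditions are equivalent because $f_j$ is a quasi-isomorphism. If they hold, the map of fibers is a translate of the homomorphism induced by the quasi-isomorphism $g_j$, and so it is a weak equivalence. Hence $\theta_j$ is a weak equivalence.

\emph{Locality.}
Only degrees up to $\dim(L\wedge\Sigma_j)\le2k+1\le K-2k$ occur. The complex $V_j(X)$ has moderate rank in these degrees, and $L\wedge\Sigma_j$ has at most $2^{O(k)}\lambda$ nondegenerate simplices. So it suffices to compute one matrix entry, or one coordinate, at a time.

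Let $e$ be a basis element of $V_j(X)$ with support $S$, so that $|S|\le2k+1$. The projection $V_j(X)\to V_j(X_S)$ is a chain map that keeps $e$. Hence the row of $e$ in the matrix of the differential can be read off from $V_j(X_S)$. By Proposition~\ref{p:iter}, this proves (a).

The construction \eqref{e:kappa} is natural with respect to $X\to X_S$. So the coefficient of $e$ in the value of $\kappa_j$ on a given simplex can be computed in $X_S$, after deleting the coordinates that are not kept. By naturality in $L$, we may also assume that $L=\Delta^i_+$ with $i\le k+2$. Only a small number of coordinates of $c_1,\dots,c_{j-1}$ remain. We treat them as variables.

The map $z$ is assembled from maps of the cube and Dold--Kan formulas, so it has cost $k^{O(1)}$. By \eqref{e:kappa} and Proposition~\ref{p:iter}, the depth of the terms for $\theta_l$ exceeds that for $\theta_{l-1}$ by at most $k^{O(1)}$, uniformly in $l$. Thus the desired coefficient is given by an integer term of depth $k^{O(1)}$. This term has small width and constants of small bit length, and it can be written down in small time. Now (b) follows from Lemma~\ref{l:eval}.
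\end{proof}

\section{The algorithm}\label{s:alg}

\subsection{Finite coefficients}

For an Abelian group $\pi$, let $\pi[m]$ be the kernel of multiplication by $m$.

\begin{prop}\label{p:order}
Given $m\ge2$, the number
\[
|\pi_k(X)/m\pi_k(X)|\cdot|\pi_{k-1}(X)[m]|
\]
can be computed in time $(\log 2m)^{O(1)}$ times a moderate factor.
\end{prop}

\begin{proof}
\emph{A Moore space.}
Take a sequence $1=m_0,m_1,\dots,m_r=m$ with $r=O(\log m)$ in which each $m_l$, $l\geq1$, is a sum $m_a+m_b$ of two earlier members. Let $W$ have one vertex and nondegenerate edges $x_0,\dots,x_{r-1}$, and let $x_r$ be the degenerate edge. For each $l\ge1$ add a triangle with faces $x_a,x_l,x_b$. Then $W\simeq S^1\cup_me^2$.

By the Puppe sequence, the desired number is the order of $\pi_{k-2}\Map_*(W,|X|)$. By Theorem~\ref{t:dundas} and Proposition~\ref{p:tower}, we may replace $|X|$ with $T_k$. For $i\in\{k-2,k-1\}$ put
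\[
L_i:=W\wedge(\Delta^i/\partial\Delta^i),\qquad G_{i,j}:=[L_i,T_j]=\pi_i\Map_*(W,T_j).
\]
From \eqref{e:fib} we get homomorphisms $\kappa_{i,j}\colon G_{i,j-1}\to H_{-1}\CC_j(L_i)$ and exact sequences
\begin{equation}\label{e:les}
H_0\CC_j(L_i)\longrightarrow G_{i,j}\longrightarrow\ker\kappa_{i,j}\longrightarrow1 .
\end{equation}
For $i=k-2$, the image of the first map is isomorphic to $\coker\kappa_{k-1,j}$. Therefore
\begin{equation}\label{e:order}
|G_{k-2,j}|=|\ker\kappa_{k-2,j}|\cdot|\coker\kappa_{k-1,j}| .
\end{equation}
Multiplication by $m$ is null-homotopic on $\tC(L_i\wedge\Sigma_j)$. So the homology groups of $\CC_j(L_i)$ are finite and killed by $m$.

By \eqref{e:order}, it suffices to find maps $L_i\to T_j$ whose classes generate $G_{i,j}$. Indeed, evaluating $\kappa_{j+1}$ on them gives the image of $\kappa_{i,j+1}$, and hence all the orders, by induction on~$j$.

\emph{Generators.}
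Two maps $L_i\to T_j$ are multiplied in the usual way. We place them on two faces of a horn in $\Delta^{i+1}$, extend the resulting map to $W\wedge\Delta^{i+1}_+$ by filling at the levels $1,\dots,j$, and restrict to the missing face. Here $\dim(W\wedge\Delta^{i+1}_+)\le k+2$.

Since $G_{1,j}$ may be non-Abelian, we maintain a \emph{polycyclic sequence} $a_1,\dots,a_s$. This means that the subgroups $G^{(l)}=\langle a_l,\dots,a_s\rangle$ form a subnormal series, with $G^{(1)}$ the whole group. Suppose that we have such a sequence for $G_{i,j-1}$. The lattice
\[
\Bigl\{\nu\in\Z^s:\ \sum_l\nu_l\,\kappa_{i,j}(a_l)=0\Bigr\}
\]
contains $m\Z^s$. So we can compute an upper triangular basis $\nu^{(1)},\dots,\nu^{(s)}$ of it with entries in $\{0,\dots,m\}$. Put $a'_l:=a_l^{\nu^{(l)}_l}\cdots a_s^{\nu^{(l)}_s}$, computed by repeated squaring.

Each element of $G^{(l)}\cap\ker\kappa_{i,j}$ has the form $a_l^{\nu_l}\cdots a_s^{\nu_s}$ for a lattice vector $\nu$ whose first $l-1$ entries vanish. Thus $\nu_l$ is a multiple of $\nu^{(l)}_l$, and the element differs from a power of $a'_l$ by an element of $G^{(l+1)}\cap\ker\kappa_{i,j}$. It follows that $a'_1,\dots,a'_s$ is a polycyclic sequence for $\ker\kappa_{i,j}$.

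We lift each $a'_l$ to $T_j$ by solving $Dc=\kappa_j(a'_l)$. Then we append the maps $(0,\dots,0,c)$, where $c$ runs through a basis of the cycles in $\CC_j(L_i)_0$. By \eqref{e:les}, the result is a polycyclic sequence for $G_{i,j}$.

\emph{Running time.}
All the linear systems solved in filling and lifting have one of $O(k)$ fixed matrices, and we compute their Smith normal forms once. So there is a bound $R$, equal to $(\log2m)^{O(1)}$ times a moderate factor, with the following properties. These matrices have at most $R$ rows and columns, and the bases of cycles have entries of at most $R$ bits. Moreover, the linear operations in one level of filling or lifting add at most $R$ to the bit length.

Say that a map $(c_1,\dots,c_j)$ has \emph{size} at most $b$ if the coordinates of each $c_l$ have at most $(2\beta)^lb$ bits. Consider the product of two maps of size at most $b\ge1$. By induction on $l$ and Proposition~\ref{p:tower}(b), the $l$th component of the filler has at most
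\[
\max\bigl\{(2\beta)^lb,\ \beta(2\beta)^{l-1}(b+R)\bigr\}+R\ \le\ (2\beta)^l(b+R)
\]
bits. So the product has size at most $b+R$. The same estimate holds for a lift.

The polycyclic sequences have length at most $kR$. Hence the total number of multiplications and lifts is polynomial in $k$, $R$, and $\log m$, and so are all the sizes. Since $(2\beta)^k$ is small, all bit lengths are bounded by $(\log 2m)^{O(1)}$ times a moderate factor. Proposition~\ref{p:tower} now gives the claimed running time.
\end{proof}

\subsection{A linear approximation}

Put $\ell:=2^{k+1}$ and $c_k:=\ell!\,(k!)^{2^k}$. The number $c_k$ has small bit length and no prime factor larger than $\ell$.

\begin{prop}\label{p:lin}
In moderate time one can compute a finitely generated Abelian group $\pi'$ for which there is a homomorphism $\pi_k(X)\to\pi'$ whose kernel and cokernel are killed by~$c_k$.
\end{prop}

\begin{proof}
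Let $G$ be Kan's loop group of $X$. It is a connected simplicial group that is free in each degree, and $\pi_{k-1}(G)=\pi_k(X)$. Let $\gamma_m=\gamma_mG$ be its lower central series, $A=G/\gamma_2$, and $I\subset\Z[G]$ the augmentation ideal.

We use the following classical facts about free groups \cite[Chapter~5]{MKS}. The quotient $\gamma_m/\gamma_{m+1}$ is the Lie power $\Lie^mA$. The map $g\mapsto g-1$ embeds it in $I^m/I^{m+1}=A^{\otimes m}$, in each degree as a direct summand. There is a natural map $A^{\otimes m}\to\Lie^mA$ that restricts to multiplication by $m$ on $\Lie^mA$. We also use Curtis's theorem \cite{Cu}: for a connected, degreewise free simplicial group, $\pi_i(\gamma_m)=0$ whenever $i<\lfloor\log_2m\rfloor$.

\emph{Truncation.}
Since $A$ is connected and degreewise free, $\pi_i(A^{\otimes m})=0$ for $i<m$. So $m$ kills $\pi_i(\Lie^mA)$ for $i<m$. By Curtis's theorem, $\pi_i(\gamma_\ell)=0$ for $i<k$. The exact sequences of the filtration $\gamma_k\supseteq\dots\supseteq\gamma_\ell$ show that $\ell!$ kills $\pi_i(\gamma_k)$ for $i<k$. Hence $\ell!$ kills the kernel and the cokernel of $\pi_{k-1}(G)\to\pi_{k-1}(G/\gamma_k)$.

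\emph{The logarithm.}
In each degree, $\Z[G]/I^k$ is the truncated free associative algebra on the elements $x-1$, where $x$ runs through the free generators. Let $\gl_\Q\subset\Q[G]/I^k$ be the Lie subalgebra generated by the elements $\log x$. By the Baker--Campbell--Hausdorff formula, it contains $\log g$ for every $g\in G$. So it is preserved by the simplicial operators. Put $\gl:=\gl_\Q\cap\Z[G]/I^k$, and let $\gl^m$ consist of the elements of $\gl$ that lie in $I^m/I^k$.

The formula $\lambda(g):=k!\log g$ defines a pointed simplicial map $G/\gamma_k\to\gl$. For $g'\in\gamma_m$, $m<k$, we have
\[
\lambda(gg')\equiv\lambda(g)+k!\,(g'-1)\pmod{I^{m+1}} .
\]
So $\lambda$ induces a map from the fibration $G/\gamma_{m+1}\to G/\gamma_m$ to the fibration $\gl/\gl^{m+1}\to\gl/\gl^m$. On the fibers, it is the homomorphism $\Lie^mA\to\gl^m/\gl^{m+1}\subseteq A^{\otimes m}$ given by multiplication by $k!$.

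The elements of $\gl^m/\gl^{m+1}$ are rational Lie polynomials that lie in $A^{\otimes m}$, so they lie in $\Lie^mA$. Thus the map of fibers is injective, and $k!$ kills its cokernel. Consequently, $k!$ kills the kernels and cokernels of the induced maps of homotopy groups.

Suppose that a number $b_m$ kills the kernels and cokernels of $\pi_i(G/\gamma_m)\to\pi_i(\gl/\gl^m)$ for all $i\ge1$. The diagram chase of the five-lemma shows that $b_{m+1}=(k!\,b_m)^2$ does the same for $m+1$. Starting from $b_1=1$, we get $b_k=(k!)^{2^k-2}$. So $\pi':=\pi_{k-1}(\gl)$ has the required property.

\emph{Computation.}
For $d\le k$, the group $G_d$ has at most $2^{O(k^2)}n^2$ generators, and so $\Z[G_d]/I^k$ has moderate rank. The face operators send generators to words of length at most $2$, so their matrices are computable in moderate time. The lattice $\gl_d$ is the saturation of the span of the left-normed brackets of fewer than $k$ elements $k!\log x$. Finally, $\pi'$ is a homology group of the complex $(\gl_d,\sum_i(-1)^i\partial_i)$. For each of $d=k-2,k-1,k$, this takes a constant number of linear algebra computations of moderate size.
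\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

We compute $\pi_2(Y)=H_2(Y),\ \pi_3(Y),\dots,\pi_k(Y)$ in turn. So we may assume that $\pi_{k-1}(Y)$ is known. Write $\pi=\pi_k(Y)$.

\begin{enumerate}
\item Construct $X$ by Lemma~\ref{l:model} and $\pi'$ by Proposition~\ref{p:lin}. The groups $\pi$ and $\pi'$ have the same rank, and the same $p$-primary torsion for all primes $p>\ell$. We obtain this torsion by removing all prime factors $p\le\ell$ from the orders of the finite cyclic summands of $\pi'$. No further factoring is needed.

\item Let $\tau$ be the order of the torsion subgroup of $\pi'$, and put $E:=\lceil\log_2(c_k\tau)\rceil$. This is a moderate number. The torsion subgroup of $\pi$ is killed by $c_k\tau$. So $\pi$ has no cyclic summand of order $p^e$ with $e>E$.

\item For each prime $p\le\ell$ and each $e=1,\dots,E+1$, apply Proposition~\ref{p:order} with $m=p^e$. Divide the result by the known number $|\pi_{k-1}(Y)[p^e]|$. This gives $a_p(e):=\log_p|\pi/p^e\pi|$. Put $a_p(0):=0$.

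\item For $1\le e\le E$, the number of summands $\Z/p^e$ in the primary decomposition of $\pi$ is
\[
2a_p(e)-a_p(e-1)-a_p(e+1).
\]
Output these summands together with those found in the first step.
\end{enumerate}

Proposition~\ref{p:order} is called a moderate number of times, and $\log m$ is moderate in each call. So the total running time is moderate. \qed

\heading{Remark: complexes with perfect fundamental group. }
Simple connectivity of the input cannot be tested algorithmically. If $Y$ satisfies only the testable conditions that it is connected and $H_1(Y)=0$, then the algorithm returns $\pi_k(Y^+)$, where $Y^+$ is Quillen's plus construction.

To see this, choose a homology equivalence $X\to X^+$, where $X^+$ is $1$-connected and has one vertex. Then $\pi_i(X^+)\cong\pi_i(Y^+)$ for $i\le k$. The map induces weak equivalences on the $A_U$ with $U\neq\emptyset$. It also induces weak equivalences on the $\Lie^mA$, and hence on $G/\gamma_k$. Simple connectivity was needed only for Theorem~\ref{t:dundas} and for the truncation step of Proposition~\ref{p:lin}, and both can be applied to~$X^+$.

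\section{The lower bound}\label{s:lower}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Let $\Gamma$ be a graph with $v$ vertices and $r$ edges. Take a wedge of $v$ copies of $S^2$, and for each edge complete the corresponding $S^2\vee S^2$ to $S^2\times S^2$. The resulting space $Y$, studied in \cite{BG}, is $1$-connected and at most $4$-dimensional. It has a triangulation with $O(v+r)$ simplices.

Let $P(t)$ be the Poincar\'e series of $H_*(\Omega Y;\Q)$. Let $N(t)$ be the Hilbert series of the free associative algebra on generators $a_1,\dots,a_v$ of degree $1$, modulo the relations $a_ia_j+a_ja_i$ for the edges $ij$. These relations correspond to the attaching maps of the $4$-cells. Anick's formula \cite[Theorem~3.7]{An82} for a wedge of $v$ two-spheres with $r$ four-cells attached reads
\[
P(t)^{-1}=(1+t)N(t)^{-1}-t(1-vt+rt^2).
\]
By \cite{CF,Fr}, we have $N(t)^{-1}=\sum_j(-1)^j\omega_jt^j$, where $\omega_j$ is the number of $j$-cliques in $\Gamma$. By the Milnor--Moore theorem,
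\[
P(t)=\prod_{i\text{ odd}}(1+t^i)^{\rho_{i+1}}\prod_{i\ge2\text{ even}}(1-t^i)^{-\rho_{i+1}},
\]
where $\rho_i$ is the rank of $\pi_i(Y)$.

Thus $\omega_k$ can be computed from $\rho_2,\dots,\rho_{k+1}$ in time polynomial in $k$ and $v$. An algorithm as in the proposition would therefore detect $k$-cliques in time $F'(k)v^{o(k)}$ for a computable $F'$. By \cite{CHKX}, this contradicts the Exponential Time Hypothesis.
\end{proof}

\end{document}
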